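\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathrm{Mod}}
\newcommand{\mo}{\mathcal M}
\newcommand{\irr}{\mathcal M_{\rm irr}}
\newcommand{\su}{\mathrm{SU}_2}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Small subgroups acting on $\su$-characters]{Small subgroups of the Johnson kernel act minimally and uniquely ergodically on dense $\su$-characters}
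\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed surface of genus at least two. We prove that the Johnson kernel, and more generally every non-central normal subgroup of the mapping class group, contains a finitely generated, free, purely pseudo-Anosov subgroup whose action on the characters of dense representations $\pi_1(\Sigma)\to\su$ is minimal, uniquely ergodic and strongly ergodic. The proof combines a rescaling at the trivial representation, Sobolev estimates for an averaging operator, and a non-archimedean study of the dynamics near the non-dense representations.
\end{abstract}
\maketitle

\section{Introduction and statements}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\ge2$, with fundamental group $\pi_1$ and mapping class group $\M(\Sigma)$. This group acts on the character variety $\mo=\Hom(\pi_1,\su)/\su$. It preserves Goldman's symplectic form $\omega$ on the irreducible locus $\irr$ (see \cite{Go1}), and hence the associated probability measure $\mu$. The classes of representations with dense image form an invariant open subset $\mo^*$ of full measure.

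Goldman \cite{Go3} showed that $\mu$ is ergodic for $\M(\Sigma)$, and Previte and Xia \cite{PX} showed that every $\M(\Sigma)$-orbit in $\mo^*$ is dense. Goldman \cite{Go4} asked which smaller groups remain ergodic. Funar and March\'e \cite{FM} proved ergodicity and weak mixing for the Johnson kernel $\mathcal K(\Sigma)$, the group generated by the separating Dehn twists. Bouilly \cite{Bo} then treated the Torelli group with a compact semi-simple target, and Banerjee \cite{Ba} the monodromy groups of sufficiently ample Lefschetz pencils. All these groups contain multitwists. For an arbitrary non-central normal subgroup, March\'e and Wolff \cite{MW} proved that almost every orbit in $\mo$ is dense. A recent survey is \cite{CMS}.

Our aim is to strengthen the theorem of Funar and March\'e in two respects. The group will be finitely generated and will contain no multitwist, and the conclusion will concern all orbits and all invariant measures in $\mo^*$.

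\begin{definition}
A subgroup $\Gamma\subset\M(\Sigma)$ is \emph{purely pseudo-Anosov} if all its non-trivial elements are pseudo-Anosov. Its action is \emph{strongly ergodic} if measurable sets $E_n\subset\mo$ with $\mu(sE_n\triangle E_n)\to0$ for all $s\in\Gamma$ always satisfy $\mu(E_n)(1-\mu(E_n))\to0$.
\end{definition}

\begin{theorem}\label{main}
Every non-central normal subgroup $N$ of $\M(\Sigma)$ contains a finitely generated, free, purely pseudo-Anosov subgroup $\Gamma$ such that:
\begin{enumerate}
\item every $\Gamma$-orbit in $\mo^*$ is dense in $\mo$;
\item every $\Gamma$-invariant Radon measure on $\mo^*$ is a multiple of $\mu$;
\item the action of $\Gamma$ on $(\mo,\mu)$ is strongly ergodic and weakly mixing.
\end{enumerate}
\end{theorem}

These three properties pass to larger groups, and in particular to $N$. Strong ergodicity cannot be improved to a spectral gap:

\begin{theorem}\label{torelli}
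Let $N$ be a non-trivial normal subgroup of $\M(\Sigma)$ contained in the Torelli group, for instance $\mathcal K(\Sigma)$ or any term of the Johnson filtration. Then $N$ satisfies (1), (2) and (3), but it has almost invariant unit vectors in the orthogonal complement of the constants in $L^2(\mo,\mu)$.
\end{theorem}

\begin{remark}
The set $\mo^*$ is optimal in (1), since its complement is closed and invariant. Some hypothesis on $N$ is also needed. The handlebody group contains independent pseudo-Anosov elements, but it preserves the closed set of characters which extend over the handlebody, and this set meets $\mo^*$.
\end{remark}

\begin{remark}
The proof gives no bound on the rank of $\Gamma$. Rank one is impossible, because an action of $\Z$ on a non-atomic probability space is never strongly ergodic. We do not know whether rank two can always be achieved, nor whether every subgroup containing two independent pseudo-Anosov elements is ergodic.
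\end{remark}

After recalling some facts in Section 2, we show in Section 3 that $N$ approximates every symplectic $1$-jet in suitable charts near the trivial representation. Working at this point, with the quartic term of separating traces, is the idea of \cite{FM}. Producing flows from commutators close to the identity is in the spirit of \cite{Gh,LoR}. In Section 4 we find finitely many elements of $N$ which satisfy the theorem on a small open set. The Sobolev estimate used there is a local version of one due to DeWitt and Dolgopyat \cite{DD}, and the energy estimates are drift arguments of the kind used in \cite{BQ}. In Section 5 we find finitely many elements which push points away from $\mo\setminus\mo^*$, using Skolem's method of interpolating iterates (compare \cite{Po}). As in \cite{MW}, normality is exploited through words in two twists that are conjugate under $N$. The proofs are completed in Section 6.

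\section{Trace functions and twist flows}

Set $d=6g-6$. For a closed curve $\gamma$ write $t_\gamma(\rho)=\tr\rho(\gamma)=2\cos\theta_\gamma(\rho)$, with $\theta_\gamma\in[0,\pi]$. Simple curves are assumed essential, and two of them \emph{meet} if their geometric intersection number is positive. Besides the theorem of Previte and Xia quoted above, we use the following facts.

\smallskip
(a) There are non-separating simple curves $\gamma_1,\dots,\gamma_m$ whose traces $t_1,\dots,t_m$ generate the character ring \cite{GX}. They embed $\mo$ in $\R^m$ as a compact semi-algebraic set, on which mapping classes act polynomially. The dense subset $\irr$ is a connected $d$-manifold consisting of smooth points of the character variety.

(b) Split $\pi_1$ along a simple curve $\gamma$. The Dehn twist $T_\gamma$ has a \emph{standard lift} to $\mathrm{Aut}(\pi_1)$, which multiplies the stable letter by $\gamma$ or conjugates one factor by $\gamma$. Replacing $\rho(\gamma)$ in this operation by the element of angle $\tau$ in its one-parameter subgroup gives a $2\pi$-periodic flow $\Psi_\gamma^\tau$ on $\{t_\gamma\ne\pm2\}$. For a suitable normalization of $\omega$, this is the Hamiltonian flow of $\theta_\gamma$, and $T_\gamma(y)=\Psi_\gamma^{\theta_\gamma(y)}(y)$. The Hamiltonian fields $\Ham(t_\gamma)$ are polynomial \cite{Go2,GX}.

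(c) Distinct simple curves have distinct trace functions on $\mo$ \cite{CM}. Hence non-central mapping classes act non-trivially, and $\{t_\gamma,t_\delta\}\not\equiv0$ when $\gamma$ and $\delta$ meet.

(d) A non-central normal subgroup of $\M(\Sigma)$ is infinite. An infinite normal subgroup of a finite index subgroup contains two independent pseudo-Anosov elements \cite{Iv}. Taking commutators of large powers, one sees that a finite intersection of such subgroups is infinite. If $\gamma$ and $\gamma'$ meet and $n\ge2$, then $T_\gamma^n$ and $T_{\gamma'}^n$ generate a free group of rank two \cite{HT}. If moreover $\gamma'=s\gamma$ with $s$ in a normal subgroup $N$, the two generators agree modulo $N$, so the commutator subgroup of this free group lies in $N$.

(e) The normal closure of a suitable power of a pseudo-Anosov element is free and purely pseudo-Anosov \cite[Theorem 2.31]{DGO}.

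\smallskip
We also need an equation for $\mo\setminus\mo^*$. Identifying opposite sides of a $4g$-gon gives generators $e_1,\dots,e_{2g}$ of $\pi_1$ which are simple loops crossing pairwise exactly once. Each $[e_i,e_j]$ with $i\ne j$ is then a separating simple curve. Set
$$h_0=\sum_{i<j}(2-t_{[e_i,e_j]}),\qquad h_\kappa=\sum_{\kappa(\gamma_i)=-1}t_i^2,\qquad h_p=\sum_i(t_i-t_i(p))^2 .$$
Here $\kappa$ runs over the non-trivial homomorphisms $\pi_1\to\{\pm1\}$, and $p$ over the finitely many \emph{polyhedral} points, whose image is binary tetrahedral, octahedral or icosahedral. The zeros of $h_0$ are the abelian characters, and those of $h_\kappa$ are the fixed points of $[\rho]\mapsto[\kappa\rho]$.

Let $h$ be the product of all these functions. By the classification of closed subgroups of $\su$, we have $h\ge0$ and $\mo^*=\{h>0\}$. The zero set of $h$ has dimension at most $2g\le d-2$, so $\mo^*$ is connected.

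From now on, $N$ is a non-central normal subgroup of $\M(\Sigma)$.

\section{Dynamics around the trivial representation}

Put $K=[-1,1]^d$.

\begin{proposition}\label{jets}
For small $\eps>0$ there are charts $\psi_\eps:(-2,2)^d\to\irr$, whose images shrink to the trivial representation and in which $\omega$ is a constant multiple of the standard form, with the following properties.
\begin{enumerate}
\item Each element of the Torelli group, read in $\psi_\eps$, tends to the identity in $C^\infty_{\rm loc}$ as $\eps\to0$.
\item Given a finite set $\mathcal A\subset\Sp_d(\R)$ and $\tau>0$, there is $r_0>0$ such that, for all $b,c\in K$ and $A\in\mathcal A$, suitable elements $s(\eps)\in N$, read in $\psi_\eps$, converge in $C^1$ on the ball $B(c,r_0)$ to a map $f$ with $f(c)=b$ and $\|Df-A\|<\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a_i,b_i$ be standard generators of $\pi_1$ and $H=H_1(\Sigma,\R)$. For $u\in\Hom(H,\mathfrak{su}_2)$ send each generator $a$ to $\exp(\eps u(a))$. For small $\eps\neq0$ this is a representation exactly when
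$$m_\eps(u)=\eps^{-2}\log\prod_i[\exp\eps u(a_i),\exp\eps u(b_i)]$$
vanishes. The map $m_\eps(u)$ is analytic at $\eps=0$, and $m_0(u)=\sum_i[u(a_i),u(b_i)]$. Where $u$ has rank at least $2$, the map $m_0$ is a submersion and $\mathrm{SO}_3$ acts freely. So, near $\eps=0$, the quotients $\{m_\eps=0,\ \operatorname{rank}u\ge2\}/\mathrm{SO}_3$ form an analytic family of manifolds, locally identified with $\irr$ for $\eps>0$.

A tangent vector $v$ corresponds to a cocycle $\eps v+O(\eps^2)$. By the cup product formula for $\omega$, the form $\eps^{-2}\omega$ therefore extends analytically to $\eps=0$, where it is a multiple of the reduced symplectic form of the moment map $m_0$. Fix a point $y_0=[u_0]$ of the fibre $\eps=0$ with $\operatorname{rank}u_0=\min(g,3)$, and let $Y$ be its connected component in that fibre.

A mapping class $s$ acts analytically on this family, and at $\eps=0$ it acts through its action on $H$. If $s$ is in the Torelli group, it is thus the identity on $Y$. Whenever
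$$s_\eps=\mathrm{id}+\eps^nX_{s,n}+O(\eps^{n+1}),\qquad n\ge1,$$
in product charts along $Y$, the coefficient $X_{s,n}$ is a well-defined analytic symplectic vector field on $Y$. For a commutator we have $X_{[s,s'],n+n'}=\pm[X_{s,n},X_{s',n'}]$. Let $\mathfrak n$ be the span of the fields $X_{s,n}$ with $s\in N$.

The space $\mathfrak n$ has infinite dimension. Indeed, by (d) applied to separating curves, $N$ contains a non-abelian free subgroup of the Torelli group. Its non-trivial elements have finite order of contact with the identity, by (c) and analyticity. Its lower central series then gives non-zero fields $X_{s,n}$ with $n$ arbitrarily large. As $(\eps,\lambda u)$ and $(\lambda\eps,u)$ define the same representation, $X_{s,n}$ has weight $n$ under dilations, so fields with different $n$ are independent.

For $x,y\in H$ define functions on $Y$ by
$$q(x,y)=\langle u(x),u(y)\rangle,\qquad r_{x,y}=q(x,x)q(y,y)-q(x,y)^2 .$$
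The $q(x,y)$ span the Hamiltonians of the action of $\Sp(H)$. Suppose that $\gamma$ bounds a one-holed torus with homology basis $x,y$. Its holonomy is $\exp(\pm\eps^2[u(x),u(y)]+O(\eps^3))$, so $\theta_\gamma^2$ is a non-zero constant times $\eps^4r_{x,y}+O(\eps^5)$. Since $T_\gamma$ is the time-one map of $\theta_\gamma^2/2$, the field $X_{T_\gamma,2}$ is a non-zero constant times $\Ham(r_{x,y})$. By Zariski density of $\Sp_{2g}(\Z)$ and homogeneity, these functions span all the $r_{x,y}$ with $x,y\in H$, as in \cite{FM}. The Lie algebra $\mathfrak k$ generated by all the $\Ham(r_{x,y})$ therefore satisfies
$$[\mathfrak{sp}(H),\mathfrak k]\subset\mathfrak k,\qquad[\mathfrak k,\mathfrak n]\subset\mathfrak n .$$

Call a vector space of analytic symplectic fields on $Y$ \emph{full} if it realizes every $1$-jet of symplectic field at $y_0$. The next two lemmas are proved below.

\begin{lemma}\label{full}
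The Lie algebra $\mathfrak{sp}(H)+\mathfrak k$ is full, and $\mathfrak k$ contains a non-zero field vanishing at $y_0$.
\end{lemma}

\begin{lemma}\label{ideal}
If $\mathfrak a$ is full, $[\mathfrak a,\mathfrak b]\subset\mathfrak b$, and $\mathfrak b$ contains a non-zero field vanishing at $y_0$, then $\mathfrak b$ is full.
\end{lemma}

It follows that $\mathfrak k$ is full, and then that $\mathfrak n$ is full. Choose Darboux charts $\psi_\eps$ near $y_0$, smooth in $\eps$ and rescaled to have domain $\Omega=(-2,2)^d$. Take them so small that $\mathfrak n$ realizes all symplectic $1$-jets at every point of $\Omega$. Property (1) is clear.

The lifts of the $X_{s,n}$, $s\in N$, span the tangent spaces of the connected manifold $\Omega\times\Sp_d(\R)$ of symplectic frames. Hence, for given $b,c,A$, some composition $f$ of their local flows satisfies $f(c)=b$ and $Df(c)=A$. Nearby pairs $(b,c)$ are handled by composing $f$ with further short flows, so compactness gives a uniform $r_0$. Finally, by convergence of Euler's scheme, $s_\eps^{\lfloor t/\eps^n\rfloor}$ tends in $C^1$ to the time $t$ flow of $X_{s,n}$. This proves (2).
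\end{proof}

\begin{proof}[Proof of Lemma \ref{full}]
The equation $m_0(u)=0$ says that the three components of $u$ span an isotropic subspace of $H^*$. By Witt's theorem, the $\Sp(H)$-orbit of $y_0$ is open. So $dq$ embeds $T=T_{y_0}Y$ in the space of symmetric forms on $H$. Let $\mathfrak h\subset\mathfrak{sp}(T)=S^2T^*$ consist of the linear parts of the fields in $\mathfrak{sp}(H)+\mathfrak k$ that vanish at $y_0$. We must show that $\mathfrak h=S^2T^*$.

Subtracting from $r_{x,y}$ its affine approximation in $q$ at $q(y_0)$, we see that $\mathfrak h$ contains the quadratic forms
$$B_{x,y}(v)=v(x,x)v(y,y)-v(x,y)^2,\qquad v\in T.$$
Take $0\ne x\in\ker u_0$ and $y\notin\ker u_0$. The tangent vector $v$ given by $\zeta\in\mathfrak{sp}(H)$ has $v(x,x)=0$ and $v(x,y)=\langle u_0(\zeta x),u_0(y)\rangle$, and $\zeta x$ is arbitrary. So $B_{x,y}=-l^2$ for a non-zero $l\in T^*$. For this pair, $r_{x,y}$ itself has a critical point at $y_0$ with non-zero Hessian, which gives the second assertion.

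We claim that $\mathfrak h$ is irreducible. Otherwise there is an invariant subspace $E\ne0$ whose symplectic orthogonal $E'$ has dimension at least $3$. For $v\in E$ and $w\in E'$, polarizing $B_{x,y}$ gives
$$v(x,x)w(y,y)+v(y,y)w(x,x)=2v(x,y)w(x,y)\qquad(x,y\in H).$$
Diagonalize $v$ in a basis $(x_i)$. If $v(x_i,x_i)\ne0$, then $w=-c_iv$ on the span of the other basis vectors, where $c_i=w(x_i,x_i)/v(x_i,x_i)$. In particular $c_i=-c_j$ for any two such indices. The space of solutions $w$ is therefore zero if $\operatorname{rank}v\ge3$. It has dimension at most $2$ if $\operatorname{rank}v=2$, and at most $2g$ if $\operatorname{rank}v=1$. Thus all non-zero elements of $E$ have rank one, so $\dim E=1$ and $6g-7\le2g$. This is false for $g\ge2$.

The orbit $O$ of $l$ under the connected group with Lie algebra $\mathfrak h$ consequently spans $T^*$. By analyticity, $\omega(l_1,l_2)\ne0$ on a dense subset of $O\times O$. Since $\{l_1^2,l_2^2\}=4\omega(l_1,l_2)l_1l_2$, we get $l_1l_2\in\mathfrak h$ for all $l_1,l_2\in O$.
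\end{proof}

\begin{proof}[Proof of Lemma \ref{ideal}]
Brackets with fields of $\mathfrak a$ having suitable values at $y_0$ lower the order of vanishing by one. So some element of $\mathfrak b$ vanishes to order exactly one. The linear parts of the elements of $\mathfrak b$ vanishing at $y_0$ then form a non-zero ideal of the simple algebra $\mathfrak{sp}(T)$. One more bracket gives all values at $y_0$.
\end{proof}

\section{Local minimality and local unique ergodicity}

\begin{proposition}\label{local}
There are a finitely generated subgroup $\Gamma_0\subset N$ and a non-empty open set $D\subset\mo^*$ such that:
\begin{enumerate}
\item a closed $\Gamma_0$-invariant subset of $\mo$ which meets $D$ contains $D$;
\item a $\Gamma_0$-invariant Radon measure on $\mo^*$ is proportional to $\mu$ on $D$;
\item if $f\in L^2(\mo,\C^n)$ satisfies $f\circ s=R_sf$ with $R_s$ unitary, for all $s\in\Gamma_0$, then $f$ is almost everywhere constant on $D$;
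\item a bounded sequence $f_n$ in $L^2(\mo)$ with $\|f_n\circ s-f_n\|_2\to0$ for all $s\in\Gamma_0$ is precompact in $L^2(D)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this section $C$ denotes constants depending only on $d$, and $\lambda>0$ is small in terms of $d$. We first choose a finite family $\mathcal A$ of symmetric symplectic matrices, stable under inversion, such that for $v\ne0$
\begin{equation}\label{expand}
\E_{A\in\mathcal A}|Av|^{-\alpha}\le\lambda|v|^{-\alpha}\quad\text{for }\alpha=\tfrac12,\ d-\tfrac12,\qquad\min_{A\in\mathcal A}|Av|\le\tfrac14|v|,
\end{equation}
where $\E$ denotes the average. To construct it, let $a_R=\mathrm{diag}(R\,\mathrm I,R^{-1}\mathrm I)$. The mean of $|a_Rv|^{-d}$ over the unit sphere is $1$, because $a_R$ preserves volume, while $|a_Rv|\to\infty$ almost everywhere as $R\to\infty$. By uniform integrability, the mean of $|a_Rv|^{-\alpha}$ tends to $0$ for $0<\alpha<d$. Since $\mathrm U_{d/2}$ is transitive on the sphere, a sufficiently equidistributed family of unitary conjugates of $a_R^{\pm1}$, with $R$ large, will do.

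Tile $K$ by closed cubes $Q$ of small side $r$ and centre $c_Q$, and write $2Q$, $3Q$ for the concentric open dilates. Let $D$ be the interior of $K$, and let $\mathcal B$ be a grid in $[-\frac12,\frac12]^d$ much finer than $r$. For each $Q$, $A\in\mathcal A$ and $b\in\mathcal B$, Proposition \ref{jets} gives an element $s=s_{Q,A,b}$ of $N$ which is $C^1$-close on $3Q$ to $x\mapsto b+A(x-c_Q)$. We choose successively $\tau$, $r$, $\mathcal B$ and $\eps$ so that the following hold in the chart $\psi_\eps$, which is fixed from now on.
\begin{itemize}
\item[(P1)] We have $s(2Q)\subset b+A(3Q-c_Q)\subset D$, and $s$ is within $r/100$ of its affine model on $2Q$. The maps $s:2Q\to s(2Q)$ and $s^{-1}$ change distances and lengths of covectors as $A$ and $A^{-1}$ do, up to a factor $2$.
\item[(P2)] For fixed $Q$, $A$ and $y$, the proportion of $b$ with $y\in s(2Q)$ is at most $Cr^d$.
\item[(P3)] For fixed $Q$ and $A$, we have $s(2Q)\cap2Q=\emptyset$ for at least half of the $b$.
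\end{itemize}
Let $\Gamma_0$ be generated by these elements. They preserve Lebesgue measure in the chart. Below, $\E$ is the average over $(A,b)$. Choose $p_Q\ge0$ in $C_c^\infty(2Q)$ such that $\chi=\sum p_Q$ is at most $1$ and equals $1$ on $K$. Define mutually adjoint operators on distributions by
$$Pu=\E\sum_Qs_*(p_Qu),\qquad P^*u=\E\sum_Qp_Q\,(u\circ s).$$
Put $2\sigma=d-\frac12$, so that $\sigma>1$. The \emph{energy} of a measure $\nu$ is $\iint|x-y|^{-1/2}d\nu\,d\nu$. By the Fourier expression of this integral, a compactly supported measure of finite energy lies in the Sobolev space $H^{-\sigma}(\R^d)$. The next two lemmas are proved at the end of the section.

\begin{lemma}\label{energy}
A $\Gamma_0$-invariant measure which is finite on $K$ has finite energy on $K$. If a closed $\Gamma_0$-invariant set $F$ meets $K$, then $F\cap K$ carries a probability measure of finite energy.
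\end{lemma}

\begin{lemma}\label{gap}
There is a finite rank projection $\Pi$ of $H^{-\sigma}$, commuting with $P$ and with image in $H^\sigma$, such that $P^n(1-\Pi)\to0$ in operator norm on $H^{-\sigma}$ and on $L^2$. The same holds for $P^*$. It also holds for vector-valued distributions, when each term of the sum is multiplied by a unitary matrix.
\end{lemma}

We start with (3). The function $\chi f$ is fixed by $u\mapsto\E\sum p_QR_s^{-1}(u\circ s)$, so it lies in $H^\sigma\subset H^1$. By \eqref{expand} and Jensen's inequality, $\E|A^{-1}v|^2\ge\lambda^{-4}|v|^2$. With (P1) and (P2) this gives
$$\frac1{4\lambda^4}\int_D|\nabla f|^2\le\E\sum_Q\int_Q|(\nabla f)\circ s|^2\le C\int_D|\nabla f|^2 .$$
So $\nabla f=0$ on $D$.

For (1), let $\nu_0$ be the measure on $F\cap K$ given by Lemma \ref{energy}. All the $P^n\nu_0$ are probability measures on $F\cap K$. By Lemma \ref{gap}, a weak limit point lies in the image of $\Pi$, and so is absolutely continuous. Hence $\mu(F\cap D)>0$, and (3) applied to $1_F$ gives $D\subset F$. Applying this to $F=\{h=0\}$ shows that $D\subset\mo^*$. By (P1), each $2Q$ lies in $\mo^*$ too.

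For (2), let $\nu$ be invariant. Each $p_Q\nu$ has finite energy, by Lemma \ref{energy} and (P1). So $\chi\nu$ lies in $H^{-\sigma}$. It is fixed by $P^*$, hence lies in $H^\sigma$. The argument for (3) shows that its density is constant on $D$.

For (4), we have $(1-P^*)(\chi f_n)\to0$ in $L^2$. By Lemma \ref{gap}, the distance from $\chi f_n$ to a fixed finite-dimensional space tends to $0$.
\end{proof}

\begin{proposition}\label{minimal}
We have $N\cdot D=\mo^*$, and every $N$-orbit in $\mo^*$ is dense.
\end{proposition}

\begin{proof}
For $\phi\in\M(\Sigma)$, the open set $\phi(N\cdot D)$ is $N$-invariant. By normality and Proposition \ref{local}(1), each $N$-orbit in this set is dense in it. Two such sets are therefore equal or disjoint. By \cite{PX} they cover $\mo^*$, which is connected.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
An orbit which meets $K$ meets it in an infinite set. Indeed, using two values of $b$ at distance about $r/10$, we find two distinct points of the orbit in $D$ at distance less than $r/2$. They lie in a common $2Q$. By \eqref{expand} and (P1) some $s$ halves their distance, and this can be repeated.

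An invariant measure $\nu$ which is finite on $K$ thus has no atom in $K$. Let $J(\delta)$ be the part of its energy coming from pairs $x,y\in K$ with $|x-y|\ge\delta$. If $x\in Q$ and $|x-y|<r/2$, then by \eqref{expand} we have $|sx-sy|\ge|x-y|$ for at least half of the pairs $(A,b)$. By invariance of $\nu$, (P2) and \eqref{expand},
$$J(\delta)\le O(1)+2\,\E\sum_Q\iint_{\substack{x,y\in s(2Q)\\|x-y|\ge\delta}}\frac{d\nu(x)\,d\nu(y)}{|s^{-1}x-s^{-1}y|^{1/2}}\le O(1)+C\lambda J(\delta),$$
uniformly in $\delta$. This proves the first assertion.

If $F\cap K$ has Hausdorff dimension greater than $\frac12$, the second assertion follows from Frostman's lemma. Otherwise each $F\cap2Q$ has dimension at most $\frac12$, so its coordinate projections are null. Move the walls of the tiling slightly, the outer ones outwards, so that they miss $F$. The new boxes cut out disjoint compact sets $F_Q\subset2Q$, open in $F$, whose union $F'$ contains $F\cap K$ and is therefore infinite.

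Among the subsets of $F'$ with $n$ elements, let $S$ minimize
$$I(S)=\sum_{x\ne y\in S}|x-y|^{-1/2}.$$
Suppose $s(2Q)\cap2Q=\emptyset$. Consider the involution of $F'$ equal to $s$ on $F_Q$, to $s^{-1}$ on $sF_Q$, and to the identity elsewhere. These three pieces are compact and disjoint, so minimality gives
$$I(S\cap F_Q)\le I(s(S\cap F_Q))+I(s^{-1}(S\cap sF_Q))+O(n^2).$$
Averaging over $(A,b)$ and using (P1)--(P3) and \eqref{expand}, we get
$$\tfrac12I(S\cap F_Q)\le2\lambda I(S\cap F_Q)+C\lambda r^dI(S)+O(n^2).$$
Now sum over $Q$. As $\sum_QI(S\cap F_Q)=I(S)+O(n^2)$, we obtain $I(S)=O(n^2)$. A weak limit of the uniform measures on these sets $S$ therefore has finite energy. Restrict it to some $F_Q$ of positive mass, push it into $K$ by one of the maps $s$, and normalize.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gap}]
We use the standard pseudodifferential calculus \cite[\S18.1]{Ho}. Let $J=(1-\Delta)^{-\sigma/2}$. Up to a compact operator applied to $u$, the function $Js_*(p_Qu)$ is supported in $s(2Q)$. By (P2) and the Cauchy--Schwarz inequality,
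$$\|Pu\|_{H^{-\sigma}}^2\le C\,\E\sum_Q\|Js_*(p_Qu)\|_2^2+\|Ru\|_2^2,$$
with $R:H^{-\sigma}\to L^2$ compact. The sum is the quadratic form of a pseudodifferential operator with compactly supported kernel and principal symbol
$$\E\sum_Qp_Q(x)^2\,|Ds(x)^{-\mathsf T}\xi|^{-2\sigma}\le C\lambda|\xi|^{-2\sigma}.$$
By G\aa rding's inequality, the essential norm of $P$ on $H^{-\sigma}$ is at most $(C\lambda)^{1/2}\le\frac12$. For $P^*$ the supports $2Q$ have bounded overlap, and the symbol at $(y,\xi)$ is $\E\sum p_Q(s^{-1}y)^2|Ds^{\mathsf T}\xi|^{-2\sigma}$. It satisfies the same bound, by (P2) and \eqref{expand}. By duality, both operators also have essential norm at most $\frac12$ on $H^\sigma$.

For $|z|>\frac12$ and $j\geq1$, the operator $L=(z-P)^j$ is thus Fredholm of index $0$ on $H^{\pm\sigma}$. Hence
$$\dim\ker_{H^\sigma}L=\dim\ker_{H^{-\sigma}}L^*\ge\dim\ker_{H^\sigma}L^*=\dim\ker_{H^{-\sigma}}L .$$
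So these generalized eigenspaces of $P$ are the same in both spaces, and likewise for $P^*$. The spectral projection $\Pi$ for $\{|z|\ge1\}$ is therefore the same finite rank operator on both. We have $P^n(1-\Pi)\to0$ on $H^{\pm\sigma}$, hence on $L^2$ by interpolation. The argument is symmetric in $P$ and $P^*$, and unitary factors change none of the estimates.
\end{proof}

\section{Dynamics around the non-dense representations}

Since $\mo^*$ is not compact, Proposition \ref{minimal} does not by itself provide a finitely generated group. The missing ingredient is the following.

\begin{proposition}\label{escape}
There are a finite set $S\subset N$ and $\eta>0$ such that every $x\in\mo$ with $0<h(x)<\eta$ satisfies $h(sx)>h(x)$ for some $s\in S$.
\end{proposition}

Let $\M'$ be the normal subgroup of finite index which fixes every $\kappa$ and every polyhedral point. We may assume that $N\subset\M'$. To each factor $h_j$ of $h$ we attach a set $\mathcal S$ of simple curves:
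\begin{itemize}
\item[-] for $h_0$, the separating curves;
\item[-] for $h_\kappa$, the curves with $\kappa(\gamma)=-1$;
\item[-] for $h_p$, the non-separating curves.
\end{itemize}
For $\gamma\in\mathcal S$, the angle $\theta_\gamma$ has a constant value $\theta_\gamma^0$ on $\{h_j=0\}$, and $\rho(\gamma)^{120}=1$ there. Set
$$H_\gamma=60(\theta_\gamma-\theta_\gamma^0)^2,\qquad Y_\gamma=\Ham(H_\gamma),\qquad U_\gamma=T_\gamma^{120}\in\M'.$$
The group $\M'$ permutes the functions $H_\gamma$. Each of them is an analytic function of $t_\gamma$ near $t_\gamma^0=2\cos\theta_\gamma^0$, even when $t_\gamma^0=\pm2$. So $H_\gamma$ and $Y_\gamma$ extend analytically to a neighbourhood of $\{h_j=0\}$ in $\R^m$. By (b), $U_\gamma$ is the time-one map of the flow $\Phi_\gamma^t$ of $Y_\gamma$. The three lemmas of this section are proved after the proposition.

\begin{lemma}\label{span}
Fix a factor $h_j$.
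\begin{enumerate}
\item There are finitely many $H_\gamma$ whose $2$-jets span all $2$-jets of functions, modulo constants, on a dense open subset of $\irr$.
\item There are finitely many $\gamma\in\mathcal S$ such that the polynomial fields $(t_\gamma-t_\gamma^0)\Ham(t_\gamma)$ span the tangent space at every point of $\mo^*$. Near $\{h_j=0\}$ these fields are analytic multiples of the $Y_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{escape}]
Suppose the statement is false. Enumerating $N$, we find points $x_n=[\rho_n]$ with $0<\eta_n=h(x_n)\to0$ such that, for each $s\in N$, we have $h(sx_n)\le h(x_n)$ for large $n$.

Fix a non-principal ultrafilter. Let $\K$ be Robinson's asymptotic field \cite{LR}: the real sequences which are $O(\eta_n^{-a})$ for some $a$, modulo those which are $O(\eta_n^a)$ for all $a$, both along the ultrafilter. It is real closed, and it is complete for the non-archimedean absolute value
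$$\|(a_n)\|=\exp\bigl(-\lim\log|a_n|/\log\eta_n\bigr).$$
This absolute value is trivial on $\R$, and $0\le a\le b$ implies $\|a\|\le\|b\|$. The residue field $k$ is real closed. By Hensel's lemma we may lift it to a subfield of $\K$ containing $\R$. By Tarski's principle, semi-algebraic statements over $\R$ remain true over $\K$ and $k$.

The $\rho_n$ define a representation $\rho:\pi_1\to\su(\K)$. Its character $x$ satisfies $\|h(x)\|=e^{-1}$ and
\begin{equation}\label{max}
h(sx)\le h(x)\qquad\text{for all }s\in N .
\end{equation}
The reduction $\rho_0:\pi_1\to\su(k)$ of $\rho$ is a zero of some factor $h_j$. Fix this factor and its set $\mathcal S$. The real limit $z$ of the $x_n$ along the ultrafilter is also a zero of $h_j$. Let $\Lambda$ be the group generated by the $U_\gamma$, $\gamma\in\mathcal S$. It fixes $z$, and the standard lifts of its generators fix $\rho_0$.

A \emph{test group} is a group $L=\langle U_\gamma,U_{s\gamma}\rangle$, where $\gamma\in\mathcal S$, $s\in N$ and $s\gamma$ meets $\gamma$. For each $\gamma$, a large power of a pseudo-Anosov element of $N$ can serve as $s$. By (d), $L$ is free and $[L,L]\subset N$. It acts on $H^1(\pi_1,\ad\rho_0)$ through the standard lifts. The following two consequences of \eqref{max} contradict each other, and this proves the proposition.
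\end{proof}

\begin{lemma}\label{linear}
Some test group acts on $H^1(\pi_1,\ad\rho_0)$ through a solvable group.
\end{lemma}

\begin{lemma}\label{nonlinear}
No test group acts on $H^1(\pi_1,\ad\rho_0)$ through a solvable group.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{span}]
On $\irr$, the function $H_\gamma$ is analytic outside $\{\rho(\gamma)=-1\}$ if $\gamma$ separates, and outside $\{\rho(\gamma)=\pm1\}$ otherwise. Cutting $\Sigma$ along $\gamma$ and counting parameters shows that these sets have codimension at least $2$. Together with (c), this shows that almost every point $y$ has the following properties:
\begin{itemize}
\item[-] $\theta_\delta(y)/\pi$ is irrational for every simple curve $\delta$;
\item[-] $\{t_\gamma,t_\delta\}(y)\ne0$ whenever $\gamma$ and $\delta$ meet;
\item[-] every $H_\gamma$ is analytic near every circle $\tau\mapsto\Psi_\delta^\tau y$.
\end{itemize}
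Fix such a point. Let $\mathcal E$ be the span of the $2$-jets at $y$ of the $H_\gamma$, modulo constants.

Given a simple curve $\delta$, choose $\gamma\in\mathcal S$ meeting it. The function $f(\tau)=H_\gamma(\Psi_\delta^\tau y)$ is periodic and non-constant, so neither $f'$ nor $f''$ vanishes identically. Let $n\to\infty$ along multiples of $120$, with $n\theta_\delta(y)\to\tau$ modulo $2\pi$. By (b), at the point $y$,
$$n^{-1}d(H_\gamma\circ T_\delta^n)\to f'(\tau)\,d\theta_\delta,\qquad n^{-2}j^2(H_\gamma\circ T_\delta^n)\to\tfrac12f''(\tau)\,(d\theta_\delta)^2 .$$
So $\mathcal E$ surjects onto $T_y^*$ and contains the span $W$ of the squares $(dt_\delta)^2$, for $\delta$ simple.

Now let $\gamma,\delta$ be any two simple curves which meet. The square of $d(t_\gamma\circ T_\delta^n)$ at $y$ lies in $W$, and it is a polynomial in $n$ and $e^{\pm in\theta_\delta(y)}$. The sequences $n^ae^{ibn\theta_\delta(y)}$ are linearly independent. So we stay in $W$ on replacing the exponentials by $1$ and $n$ by any real number. This gives $(dt_\gamma+r\,dt_\delta)^2\in W$ for all $r\in\R$, hence $dt_\gamma\,dt_\delta\in W$. Apply this to $\gamma=\gamma_i$ and $\delta=\phi\gamma_l$, where $\phi$ is a large power of a pseudo-Anosov element. By (a) we get $W=S^2T_y^*$.

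Thus finitely many $H_\gamma$ have spanning $2$-jets at $y$. They are analytic on a connected dense open set, which gives (1).

The set where the fields in (2), taken over all $\gamma\in\mathcal S$, span the tangent space is open, $\M'$-invariant and contains $y$. It contains $\mo^*$, by Proposition \ref{minimal} applied to $\M'$. Finitely many fields suffice, by Noetherianity. The last assertion holds because $dH_\gamma/dt_\gamma$ has at most a simple zero at $t_\gamma^0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Suppose first that $\rho_0$ is central, or that two factors of $h$ vanish at $\rho_0$. Then its image is central, cyclic of order $4$ or quaternion of order $8$. So $\ad\rho_0$ is a sum of three characters $\kappa:\pi_1\to\{\pm1\}$, possibly trivial. For each of them, $\M'$ acts up to sign on $H^1(\pi_1,k_\kappa)$. The kernel is infinite, since it contains a power of the twist about the boundary of a one-holed torus on which $\kappa$ is trivial. By (d), some pseudo-Anosov element of $N$ lies in all three kernels. Take a large power of it as $s$. Then $U_\gamma$ and $U_{s\gamma}$ agree up to sign on each summand, so their actions commute.

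From now on $\rho_0$ is not central, and $h_j$ is the only factor vanishing at $\rho_0$. The other factors have constant non-zero reduction on $\Lambda x$. We shall construct a vector space $V$, a positive definite quadratic or Hermitian form $\mathsf Q$ on it, a vector $\xi\in V$ and a curve $\gamma\in\mathcal S$ with the following properties, for a test group $L=\langle U_\gamma,U_{s\gamma}\rangle$.
\begin{itemize}
\item[(i)] $H^1(\pi_1,\ad\rho_0)$ is the sum of $V$ and a trivial $L$-module.
\item[(ii)] The generators act on $V$ as $U=1+\tau$ and $U'=1+\tau'$, where $\tau,\tau'$ are nilpotent of rank at most one and $\tau\xi\ne0$. Moreover $c=\tr(\tau\tau')$ lies in $k$.
\item[(iii)] $\mathsf Q(w\xi)\le\mathsf Q(\xi)$ for all $w\in[L,L]$.
\end{itemize}

\emph{Irreducible case.} Let $V=H^1(\pi_1,\ad\rho_0)\subset k^m$ be the tangent space at $[\rho_0]$, with the Euclidean form $\mathsf Q$. Let $\iota$ be multiplication by $\kappa$ if $h_j=h_\kappa$, and the constant map with value $p$ if $h_j=h_p$. It commutes with $\Lambda$, and $h_j(y)$ is proportional to $|y-\iota y|^2$. Let $\xi\in V$ be the reduction of $(x-\iota x)/|x-\iota x|$, where $|\cdot|$ is the $\K$-valued Euclidean norm. By Taylor's formula, $h_j(wx)/h_j(x)$ reduces to $\mathsf Q(w\xi)$, so \eqref{max} gives (iii).

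Choose $\gamma=\gamma_i$ with $dt_i(\xi)\ne0$. Then $\gamma\in\mathcal S$. Also $t_\gamma^0\ne\pm2$, since $\pm2$ are extremal values of $t_\gamma$. By (b), $\tau=120\,d\theta_\gamma\otimes\Ham(\theta_\gamma)$, and similarly for $\tau'$. This gives (ii).

\emph{Abelian case.} After renumbering and conjugating, $\rho(e_1)$ is diagonal with non-central reduction. Then $\rho_0=\mathrm{diag}(\chi,\bar\chi)$, with $\chi(e_1)^2\ne1$. Let $(a(w),b(w))$ be the first row of $\rho(w)$, and let $\beta=\max_i|b(e_i)|\in\K$. We have $0<\|\beta\|<1$. The reduction $u(w)$ of $\chi(w)b(w)/\beta$ satisfies $u(ww')=u(w)+\chi(w)^2u(w')$. Let $\xi$ be its class in $V=H^1(\pi_1,k[\sqrt{-1}]_{\chi^2})$. Property (i) holds, with trivial summand $H^1(\pi_1,k)$. Every cocycle $v$ satisfies
$$v([e_i,e_l])=(1-\chi(e_l)^2)v(e_i)-(1-\chi(e_i)^2)v(e_l),$$
so $\mathsf Q(v)=\sum_{i<l}|v([e_i,e_l])|^2$ is positive definite on $V$. For a commutator $w$ we have $\|a(w)-1\|\le\|\beta\|^2$ and $2-\tr\rho(w)=|1-a(w)|^2+|b(w)|^2$. Hence $h_0(\rho\circ\phi)/\beta^2$ reduces to $\mathsf Q(u\circ\phi)$ for every automorphism $\phi$ fixing $\rho_0$. This gives (iii).

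As $u(e_1)=0$ and $u\ne0$, some $\gamma=[e_1,e_l]$ has $u(\gamma)\ne0$. By (b), $\tau v=\pm120\,v(\gamma)v_\gamma$, where the cocycle $v_\gamma$ is zero on one side of $\gamma$ and equals $1-\chi^2$ on the other. A similar formula holds for $\tau'$. Since $u(\gamma)\ne0$, the character $\chi^2$ is non-trivial on both sides, so $v_\gamma$ is not a coboundary and $\tau\xi\ne0$. Finally, $UU'$ preserves the non-degenerate skew-Hermitian cup product on $V$. The traces of $UU'$ and of its inverse are therefore conjugate. Both equal $\dim V+c$, so $c\in k$.

\emph{Conclusion.} If $c=0$, then $\tau\tau'=0$ or $\tau'\tau=0$. So $L$ acts unipotently on $V$, and we are done.

Suppose $c\ne0$. Then $V$ is the direct sum of the plane $E=\operatorname{im}\tau+\operatorname{im}\tau'$ and of $\ker\tau\cap\ker\tau'$. The component $\xi_E$ of $\xi$ is non-zero. In a suitable basis of $E$,
$$U=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad U'=\begin{pmatrix}1&0\\c&1\end{pmatrix},\quad W=[U,U']=\begin{pmatrix}1+c+c^2&-c\\c^2&1-c\end{pmatrix}.$$
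Taking traces on $E$, we have $\frac12(w\xi+w^{-1}\xi)=\xi+(\frac12\tr w-1)\xi_E$. By (iii) and convexity,
$$\mathsf Q\bigl(\xi+(\tfrac12\tr w-1)\xi_E\bigr)\le\mathsf Q(\xi)\qquad\text{for all }w\in[L,L].$$
The function $r\mapsto\mathsf Q(\xi+r\xi_E)$ is strictly convex, so $\tr w-2$ cannot take both signs on $[L,L]$. We show that it does. First, $\tr W=2+c^2>2$. If $|c|$ exceeds some positive rational number, then
$$\tr(WU^nWU^{-n})=2+4c^2-(n^2-1)c^4<2$$
for large $n$. Otherwise $c$ is infinitesimal. The commutators $[U,W]$ and $[U',W]$ both have trace $2+c^4$, and
$$[U,W]-1=\begin{pmatrix}O(c^2)&-2c+O(c^2)\\c^4&O(c^2)\end{pmatrix},$$
$$[U',W]-1=\begin{pmatrix}O(c^2)&c^3\\2c^2+O(c^3)&O(c^2)\end{pmatrix},$$
where all entries are polynomials in $c$. So $\tr([U,W][U',W]^{\pm1})=2\mp4c^3+O(c^4)$, and one of these two traces is less than $2$. Hence $c\ne0$ is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nonlinear}]
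Give $\K^m$ the maximum norm associated with $\|\cdot\|$. Real polynomials are $1$-Lipschitz on its unit ball, so $\Lambda$ acts isometrically on $\mo(\K)$. For $s\in\Lambda$ put
$$\ell(s)=\sup_{y\in\Lambda x}\|sy-y\|.$$
We shall prove that $\ell$ is bounded away from $0$ on the elements of infinite order of $N\cap\Lambda$, and then deduce the lemma.

\emph{Step 1: interpolation.} Call a power series over $\K$ \emph{restricted} if its coefficients tend to $0$. A non-zero polynomial over $k$ does not vanish on all of $\Z$. So the largest norm of a coefficient of a restricted series $G(t)$ equals $\sup_{n\in\Z}\|G(n)\|$. In particular,
\begin{equation}\label{skolem}
\|G'(0)\|\le\sup_{n\in\Z}\|G(n)\|.
\end{equation}
On a representation $\rho'$ with reduction $\rho_0$, the flow $\Phi_\gamma^t$ twists by $\exp(t\log\rho'(\gamma)^{120})$. This is a restricted series in $t$ with reduction $1$, because $\|\rho'(\gamma)^{120}-1\|<1$. The same holds if $\rho'$ is itself a restricted series in $t$ with reduction $\rho_0$.

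A real analytic germ $f$ at $z\in\R^m$ can be evaluated at the points of $\Lambda x$ through their representing sequences. At such a point its Taylor coefficients have norm at most $1$, and Taylor's formula holds for increments of norm less than $1$. Put $\|f\|_\Lambda=\sup_{y\in\Lambda x}\|f(y)\|$. Applying \eqref{skolem} to $f(\Phi_\gamma^ty)$ gives
\begin{equation}\label{cauchy}
\|Y_\gamma f\|_\Lambda\le\|f\|_\Lambda\qquad(\gamma\in\mathcal S).
\end{equation}

\emph{Step 2: if $f$ vanishes on no open subset of $\irr$ near $z$, then $\|f\|_\Lambda>0$.} Consider $f$ and its iterated derivatives along the finitely many $Y_\gamma$ of Lemma \ref{span}(2). The ring of germs is Noetherian, so the ideal they span is generated by finitely many of them, say $f_1=f,\dots,f_l$. On a fixed neighbourhood of $z$, each $Y_\gamma f_i$ is an analytic combination of $f_1,\dots,f_l$. At a common zero of the $f_i$ in $\mo^*$, all derivatives of $f$ along $\mo^*$ would then vanish, which is excluded. By \L ojasiewicz's inequality, $\sum f_i^2\ge c_0h^a$ on $\mo$ near $z$, for some $c_0,a>0$. So some $f_i(x)$ is non-zero, and \eqref{cauchy} gives the claim.

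This has two consequences. First, by (c), $\ell(s)>0$ when $s\in\Lambda$ has infinite order.

Second, encode the $2$-jet of $H_\gamma$ modulo constants by the functions $\{t_i,H_\gamma\}$ and $\{t_i,\{t_l,H_\gamma\}\}$. Let $f$ be the sum of the squares of the minors that express Lemma \ref{span}(1). Then $f(\phi x)\ne0$ for some $\phi\in\Lambda$. Since $\phi$ permutes the $H_\gamma$, their $2$-jets at $x$ span all $2$-jets modulo constants over $\K$.

\emph{Step 3: the lower bound.} Let $s\in N\cap\Lambda$ have infinite order, and write $\ell=\ell(s)$. In this step $O(\cdot)$ refers to $\|\cdot\|$, with constants independent of $s$.

The point $x$ is a smooth point of the character variety. Its tangent space $T_x$ is spanned by the $Y_\gamma(x)$, by Lemma \ref{span}(2). Expanding the defining equations at $x$ shows that any $y\in\mo(\K)$ with $\|y-x\|\le\ell$ can be written $y=x+v+O(\ell^2)$, with $v\in T_x$.

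The polynomial $f_s=h\circ s-h$ satisfies $\|f_s\|_\Lambda\le\ell$. By \eqref{cauchy}, its differential on $T_x$ is $O(\ell)$. Therefore
$$\bigl(h(sx)-h(x)\bigr)+\bigl(h(s^{-1}x)-h(x)\bigr)=f_s(x)-f_s(s^{-1}x)=O(\ell^2).$$
Both terms on the left are non-positive, by \eqref{max}. So $h(sx)-h(x)=O(\ell^2)$.

Conjugation in $\Lambda$ preserves $N\cap\Lambda$ and $\ell$, so the same bound holds for every $U_\gamma^{-n}sU_\gamma^n$. Applying \eqref{skolem} to $G(t)=h(\Phi_\gamma^{-t}s\,\Phi_\gamma^tx)-h(x)$, we get
\begin{equation}\label{bracket}
(Y_\gamma f_s)(x)+(Y_\gamma h)(x)-(Y_\gamma h)(sx)=O(\ell^2).
\end{equation}
Write $sx=x+v+O(\ell^2)$ with $v\in T_x$. Let $H=\sum c_\gamma H_\gamma$ be a fixed finite $\K$-linear combination with $dH=0$ on $T_x$. In the corresponding combination of \eqref{bracket} the first terms cancel, and what remains is
$$\operatorname{Hess}_xH\,\bigl(\Ham(h)(x),v\bigr)=O(\ell^2).$$
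By Step 2, $\operatorname{Hess}_xH$ can be any symmetric form. Moreover $\Ham(h)(x)\ne0$, because $h$ has finitely many critical values on $\irr$, all of them real, while $h(x)\notin\R$. Finitely many choices of $H$ therefore give $v=O(\ell^2)$, so that $\|sx-x\|\le C\ell^2$.

This bound holds for all conjugates $\phi^{-1}s\phi$ with $\phi\in\Lambda$. Taking the supremum gives $\ell\le C\ell^2$. As $\ell>0$, we conclude that $\ell\ge1/C$.

\emph{Step 4.} Suppose that a test group $L$ acts on $H^1(\pi_1,\ad\rho_0)$ through a solvable group. It fixes the coboundaries, so its action on the space of cocycles is solvable too. This space is the dual of $\mathfrak m/\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal of $\rho_0$ in the coordinate ring over $k$ of the representation scheme. So some term $L'\subset[L,L]$ of the derived series acts trivially modulo $\mathfrak m^2$. The $n$-th term of the lower central series of $L'$ then acts trivially modulo $\mathfrak m^{n+1}$.

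Since $L'$ is free and non-abelian, this term contains an element $s_n$ of infinite order, and $s_n\in N\cap\Lambda$. We have $t_i\circ s_n-t_i\in\mathfrak m^{n+1}$, and the lifts of $\Lambda$ preserve $\mathfrak m$. Hence $\ell(s_n)\le\|\rho-\rho_0\|^{n+1}$, the norm being taken over the generators of $\pi_1$. This tends to $0$, contradicting Step 3.
\end{proof}

\section{Minimality and ergodicity on $\mo^*$}

\begin{proof}[Proof of Theorem \ref{main}]
By (d) and (e) we may replace $N$ by a smaller non-central normal subgroup which is free and purely pseudo-Anosov. Take $\Gamma_0$ and $D$ from Proposition \ref{local}, and $S$ and $\eta$ from Proposition \ref{escape}. By Proposition \ref{minimal}, the compact set $\{h\ge\eta\}$ is covered by the sets $sD$, for $s$ in a finite set $S'\subset N$. Let $\Gamma$ be generated by $\Gamma_0$, $S$ and $S'$. It is finitely generated, free and purely pseudo-Anosov.

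The set $F=\mo\setminus\Gamma D$ is compact, $\Gamma$-invariant and contained in $\{h<\eta\}$. By Proposition \ref{escape}, the maximum of $h$ on $F$ cannot be positive. Therefore
$$\Gamma D=\mo^*.$$
Assertions (1) and (2) now follow from parts (1) and (2) of Proposition \ref{local}. In particular, $\mu$ is ergodic for $\Gamma$.

An orthonormal basis of a finite-dimensional invariant subspace of $L^2(\mo)$ defines a function $f$ as in Proposition \ref{local}(3). It is almost everywhere constant on each translate of $D$, hence on the connected set $\mo^*$. So the action is weakly mixing.

Finally, let $E_n$ be asymptotically invariant sets. Any subsequence of $1_{E_n}$ has a further subsequence which converges weakly. The limit is invariant, hence equal to a constant $c$. By Proposition \ref{local}(4) the convergence is strong on $D$, so $c\in\{0,1\}$. Along this subsequence $\mu(E_n)\to c$. Thus the action is strongly ergodic.
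\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
The Torelli group contains no non-trivial central element of $\M(\Sigma)$, so Theorem \ref{main} applies to $N$. Fix a non-zero $f\in C_c^\infty((-2,2)^d)$. Let $f_\eps$ be the function $f\circ\psi_\eps^{-1}$, extended by zero and normalized in $L^2(\mo,\mu)$. By Proposition \ref{jets}(1), $\langle f_\eps\circ s,f_\eps\rangle\to1$ for every $s\in N$. The measure of the support of $f_\eps$ tends to $0$, so $\int f_\eps\,d\mu\to0$. Subtracting the mean and normalizing gives the required vectors.
\end{proof}

\end{document}
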